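# Classification of separable nuclear $\mathcal Z$-stable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify separable nuclear $\mathcal Z$-stable C\*-algebras, with arbitrary ideal structure, up to stable isomorphism, and the unital ones up to isomorphism. The invariant consists of the trace cone, the ideal-related $KK$-class, and one $KK$-element that pairs them. No universal coefficient theorem (UCT) is assumed. The proof glues Kirchberg's classification of $A\otimes\mathcal O_\infty$ to the recent classification of $A\otimes\mathcal W$. For algebras with one nontrivial ideal we compute the invariant under the UCT. This solves Problem LXVII of Schafhauser, Tikuisis and White and answers a question of Eilers, Restorff and Ruiz. The answer involves a secondary pairing, and we show that it cannot be omitted.

## 1. Introduction

### Previous results

Simple separable nuclear $\mathcal Z$-stable algebras satisfying the UCT are classified by $K$-theory and traces. This is the work of Kirchberg, Phillips, Elliott, Gong, Lin, Niu, Tikuisis, White, Winter and others; see [CGSTW]. Beyond the simple case, the best results I know are the following.

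* Kirchberg classified separable nuclear $\mathcal O_\infty$-stable algebras by ideal-related $KK$-theory; see Gabe [G2]. These algebras have no nontrivial traces.
* A recent preprint of OpenAI [OAI] classifies the algebras $A\otimes\mathcal W\otimes\mathcal K$ by their trace cones, where $\mathcal W$ is the Razak–Jacelon algebra. These algebras have no $K$-theory.
* When both are present, there are results for special inductive limits [DG, GJL], for certain extensions by $\mathcal W$ [LN], and for *full* extensions, beginning with Rørdam [R1] and Eilers, Restorff and Ruiz [ERR].

The paper [ERR] ends by asking whether all real rank zero extensions of simple classifiable algebras are classified by the six-term sequence in total $K$-theory. Problem LXVII of [STW] asks for a classification of separable nuclear $\mathcal Z$-stable algebras with exactly one nontrivial ideal. Even for simple algebras, Schafhauser [S2] asks for a compatibility condition between $KK$-theory and traces that gives classification without the UCT.

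### The main theorem

Throughout, $A$ and $B$ are separable and nuclear. The invariants of an algebra are by definition those of its stabilization. Let $T(A)$ be the compact cone of all lower semicontinuous traces $A_+\to[0,\infty]$; see [ERS]. An isomorphism of topological cones $\gamma\colon T(B)\to T(A)$ identifies the ideal lattices and the trace cones of all subquotients. We then write $X$ for the common primitive ideal space, and $A(U)$, $B(U)$ for the ideals given by an open set $U\subseteq X$.

Write $\mathcal M(\cdot)$ and $\mathcal Q(\cdot)$ for multiplier and corona algebras. For stable $B$ define
$$\iota_B\colon B\to\mathcal Q(B\otimes\mathcal W),\qquad b\mapsto b\otimes1+B\otimes\mathcal W .$$
Let $N_B(U)$ be the closed ideal generated by $\iota_B(B(U))$, and let $N_B=N_B(X)$. For a separable C\*-algebra $C$ over $X$ put
$$KK(X;C,N_B)=\varinjlim KK(X;C,S).$$
Here $S$ runs over the separable C\*-subalgebras of $N_B$, with $S(U)=S\cap N_B(U)$, and $KK(X)$ is as in [G2]. The *tracial character* of $B$ is
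$$\mathrm{ch}_B=[\iota_B]\in KK(X;B,N_B).$$

**Theorem A.** *Let $A$ and $B$ be separable, nuclear and $\mathcal Z$-stable.*

1. *A cone isomorphism $\gamma\colon T(B)\to T(A)$ functorially induces natural isomorphisms $\gamma_*\colon KK(X;C,N_A)\to KK(X;C,N_B)$.*
2. *$A\otimes\mathcal K\cong B\otimes\mathcal K$ if and only if there are a cone isomorphism $\gamma$ and an invertible $\kappa\in KK(X;A,B)$ with*
$$\mathrm{ch}_B\circ\kappa=\gamma_*(\mathrm{ch}_A).\tag{1}$$
*The isomorphism can be chosen to induce $\gamma$, and to induce $\kappa_*$ on the $K$-theory of every subquotient.*
3. *If $A$ and $B$ are unital, then $A\cong B$ if and only if there is such a pair with $\kappa_*[1_A]=[1_B]$.*

### Explicit invariants

Let $J$ have compact primitive ideal space. Write $T_f(J)$ for its cone of densely finite traces, and $\operatorname{Aff}(J)$ for the continuous linear real functions on $T_f(J)$. For $x$ in the Pedersen ideal $\operatorname{Ped}(J)$ put $\hat x(\tau)=\tau(x)$. An ideal $I\subseteq J$, also with compact primitive ideal space, gives a map $\operatorname{Aff}(I)\to\operatorname{Aff}(J)$. We write $\operatorname{Aff}(J)/\operatorname{Aff}(I)$ for its algebraic cokernel. The range need not be closed.

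Choose full positive elements $a'\in\operatorname{Ped}(I)$ and $a\in\operatorname{Ped}(J)$ with $a'\le a$. Let $H'\subseteq H$ be the hereditary subalgebras they generate. With $\mathcal U$ denoting stable unitary groups, Morita invariance gives
$$K_0(J/I)=\pi_1(\mathcal U(J),\mathcal U(I))=\pi_1(\mathcal U(H),\mathcal U(H')).$$
For a piecewise smooth path $u$ in $\mathcal U(H)$ from $1$ to a point of $\mathcal U(H')$, set
$$\rho_{J,I}[u]=\frac1{2\pi i}\int_0^1\widehat{\dot u_tu_t^*}\,dt\ \in\ \operatorname{Aff}(J)/\operatorname{Aff}(I).\tag{2}$$
By homotopy invariance of the de la Harpe–Skandalis determinant [HS], this is a well-defined homomorphism on $K_0(J/I)$. It does not depend on $(a',a)$, since any two choices are dominated by a third. For $I=0$ it is the ordinary pairing. In general it refines the ordinary pairing of $J/I$.

**Theorem B.** *Let $A$ and $B$ be separable, nuclear and $\mathcal Z$-stable. Suppose that their ideal lattices are finite chains and that their simple subquotients satisfy the UCT. Then $A\otimes\mathcal K\cong B\otimes\mathcal K$ if and only if there are isomorphisms of filtered $K$-theory and of trace cones that intertwine all the maps $\rho_{J,I}$.*

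*In particular, if there is exactly one nontrivial ideal $I$, a complete invariant consists of the six-term sequence, the cone $T(A)$, and the three maps*
$$K_0(I)\to\operatorname{Aff}(I),\qquad K_0(A)\to\operatorname{Aff}(A),\qquad K_0(A/I)\to\operatorname{Aff}(A)/\operatorname{Aff}(I).$$

**Corollary C.** *Essential real rank zero extensions of simple separable nuclear $\mathcal Z$-stable UCT algebras are classified up to stable isomorphism by the six-term sequence with its three ordered $K_0$-groups.*

So the question in [ERR] has a positive answer for these algebras, and coefficients are not needed.

**Theorem D.** *In Theorem A, suppose that $X$ is finite, and that each simple subquotient satisfies the UCT and has finitely many extremal rays of densely finite traces. Then (1) holds if and only if $\kappa$ and $\gamma$ intertwine the ordinary pairings of all subquotients.*

In these three results, adding the class of the unit gives the unital classification, by Theorem A(3). The restriction on traces in Theorem D cannot be dropped.

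**Theorem E.** *There are two separable nuclear $\mathcal Z$-stable algebras, each with exactly one nontrivial ideal and with UCT ideal and quotient, that are not stably isomorphic, although there are a $KK(X)$-equivalence and a cone isomorphism between them that intertwine the ordinary pairings of all subquotients.*

### Method

We use a unital extension $0\to\mathcal W\to P\to\mathcal O_\infty\to0$. Section 3 shows that the extension
$$0\to A\otimes\mathcal W\to A\otimes P\to A\otimes\mathcal O_\infty\to0$$
remembers $A\otimes\mathcal Z$. Its ideal and its quotient are both classified. Its Busby map has $\mathcal O_\infty$-stable domain, so it is classified by an ideal-related $KK$-class, whether or not the extension is full. That class is $\mathrm{ch}_A$.

## 2. Results used

The algebra $\mathcal W$ is simple, separable, nuclear, $KK$-contractible and $M_{2^\infty}$-stable. It has a unique tracial state $\tau_{\mathcal W}$ and no unbounded densely finite traces. We identify $T(B\otimes\mathcal W)$ with $T(B)$. We write $\approx_u$ for approximate unitary equivalence by multiplier unitaries.

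**(F1)** [OAI] Let $A,B$ be stable.

* (a) Every cone isomorphism $T(B)\to T(A)$ is induced by an isomorphism $A\otimes\mathcal W\to B\otimes\mathcal W$.
* (b) An automorphism of $B\otimes\mathcal W$ that fixes all traces is $\approx_u\mathrm{id}$.

Part (a) is the main theorem of that preprint, and (b) is a case of its norm uniqueness theorem. Results A–D depend on (a). Part (b) is used only for Theorem A(1). Theorem E uses neither.

**(F2)** [G2, Theorems F and G] Let $C$ be separable, nuclear and $\mathcal O_\infty$-stable, with $\operatorname{Prim}C=X$.

* (a) If $C'$ is another such algebra and both are stable, then every invertible element of $KK(X;C,C')$ is induced by an isomorphism over $X$.
* (b) Let $S$ be separable, with an order-preserving family of ideals $S(U)$. Let $\lambda,\mu\colon C\to S$ be \*-homomorphisms such that $\lambda(C(U))$ and $\mu(C(U))$ each generate $S(U)$, for all $U$. If $[\lambda]=[\mu]$ in $KK(X;C,S)$, then there is a continuous path of contractions $v_t\in S$ with $v_t^*\lambda(c)v_t\to\mu(c)$ and $v_t\mu(c)v_t^*\to\lambda(c)$ for all $c$.

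**(F3)** [CGSTW, Corollary C] Let $C$ be unital, separable, nuclear and UCT. Let $C'$ be unital, simple, separable, nuclear and $\mathcal Z$-stable. A morphism of Elliott invariants that takes tracial states of $C'$ to faithful traces on $C$ is induced by a unital embedding $C\to C'$.

**(F4)** [Rb, Theorems 3.2.1 and 5.1.2] Rank functions embed $\operatorname{Cu}(B\otimes\mathcal W)$, as an ordered semigroup, in the functions on $T(B)$. The image is closed under positive real multiples and contains every continuous linear function $T(B)\to[0,\infty]$.

**(F5)** (Stable uniqueness [DE, §3], with Kasparov's absorption theorem [Ka].) Let $C$ be unital, separable and nuclear, and let $L$ be separable. Let $\sigma_1,\sigma_2\colon C\to\mathcal M(L)$ be a unital Cuntz pair with zero class in $KK(C,L)$. Let $\pi$ be a faithful unital representation on a separable space $H$ with $\pi(C)\cap\mathcal K(H)=0$. Then the maps $\sigma_i\oplus(1\otimes\pi)$ are approximately unitarily equivalent by unitaries in the unitization of $L\otimes\mathcal K(\mathbb C\oplus H)$.

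**(F6)** (Kirchberg's Hahn–Banach argument; see [G1, §3].) Let $C$ be separable and nuclear, and let $\Lambda,\Lambda'\colon C\to\Omega$ be completely positive. Suppose that for each $x\ge0$, the element $\Lambda'(x)$ lies in the closed ideal generated by $\Lambda(CxC)$. Then $\Lambda'$ is a point-norm limit of finite sums of maps $x\mapsto\sum_{k,l}y_k^*\Lambda(x_k^*xx_l)y_l$.

**(F7)** If $C$ is separable and $M_{2^\infty}$-stable, then every separable subset of $\mathcal M(C)$ lies in a separable $M_{2^\infty}$-stable subalgebra [FS, Theorem B]. Full projections over a unital $\mathcal Z$-stable algebra with the same $K_0$-class are equivalent [J].

## 3. The algebra $P$

Since $\mathcal W$ has continuous scale, $\mathcal Q(\mathcal W)$ is purely infinite and simple [L]. Fix a unital copy of $\mathcal O_\infty$ in it, and let $P\subseteq\mathcal M(\mathcal W)$ be its preimage. Then $P$ is separable and nuclear, and the maps $\mathbb C\to P\to\mathcal O_\infty$ are $KK$-equivalences.

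As $\mathcal O_\infty$ has no tracial state, the canonical extension $\tau_P$ of $\tau_{\mathcal W}$ is the only tracial state on $P$. It is faithful. By (F3) there is a unital embedding $j\colon P\to\mathcal Z$.

Since $\mathcal W$ is essential in $P$, every ideal $J\subseteq B$ satisfies
$$J\otimes P=\{x\in B\otimes P: x(B\otimes\mathcal W)\subseteq J\otimes\mathcal W\}.\tag{3}$$

The next proof uses Schafhauser's trace-kernel method [S1]. It is applied only to the monotracial algebra $P\otimes\mathcal Z$, which is why the ideals and traces of $B$ cause no difficulty.

**Lemma 3.1.** *Let $C$ be separable and stable, and let $\Psi\colon B\otimes P\to C$ be a nondegenerate \*-homomorphism. Put $\psi(b)=\Psi(b\otimes1)$. Suppose that for every ideal $J\subseteq B$, the closed ideal generated by $\Psi(J\otimes\mathcal W)$ contains $\psi(J)$. Then*
$$\Psi\otimes1_{\mathcal Z}\approx_u\psi\otimes j\colon\ B\otimes P\to C\otimes\mathcal Z .$$

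*Proof.* Fix a free ultrafilter $\omega$. Put $G=P\otimes\mathcal Z$ and $\Omega=(C\otimes\mathcal Z)_\omega$, and regard $\psi(B)$ as a subalgebra of $\Omega$. Through $\Psi\otimes\mathrm{id}$, the algebra $G_\omega$ acts on $\Omega$ by multipliers that commute with $\psi(B)$.

*Step 1: tracial uniqueness.* Let $\tau_\omega$ be the limit trace on $G_\omega$ and $J_\omega$ its kernel ideal. Then $G_\omega/J_\omega$ is the ultrapower of the hyperfinite II$_1$ factor. By Connes' theorem the maps $p\mapsto p\otimes1$ and $p\mapsto1\otimes j(p)$ are unitarily equivalent in this quotient. The unitary is an exponential, so it lifts to a unitary $v\in G_\omega$. Put
$$\sigma_1(p)=p\otimes1,\quad\sigma_2(p)=v(1\otimes j(p))v^*,\quad E=C^*(\sigma_1(P),\sigma_2(P)),\quad L=E\cap J_\omega .$$
Then $\sigma_1-\sigma_2$ takes values in $L$. Since $J_\omega$ is a $\sigma$-ideal [KR], there is a positive contraction $e\in J_\omega\cap E'$ that acts as a unit on $L$. Put $k=1-e$.

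*Step 2: there is $s\in\Omega$ such that*
$$Ls=0,\qquad s^*\psi(b)\sigma_1(p)s=\tau_P(p)\psi(b)e\qquad(b\in B,\ p\in P).\tag{4}$$
Define completely positive maps on $B\otimes P$ by
$$\Lambda(b\otimes p)=\psi(b)\sigma_1(p)k^2,\qquad\Lambda'(b\otimes p)=\tau_P(p)\psi(b).$$
Let $x\in(B\otimes P)_+$. The ideal it generates meets $B\otimes\mathcal W$ in an ideal $J\otimes\mathcal W$. By (3), $x\in J\otimes P$, so $\Lambda'(x)\in\psi(J)$.

For nonzero $w\in\mathcal W_+$, the element $\sigma_1(w)k^2\in(\mathcal W\otimes\mathcal Z)_\omega$ has positive trace. By strict comparison, the ideal it generates contains the constant sequences $\mathcal W\otimes\mathcal Z$. So the ideal of $\Omega$ generated by $\Lambda(J\otimes\mathcal W)$ contains $\Psi(J\otimes\mathcal W)\otimes1$, and hence $\psi(J)$.

Thus (F6) applies. Since $\Lambda$ is a \*-homomorphism multiplied by a commuting positive element, we get, on any finite set and to any tolerance,
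$$\Lambda'(x)\approx\sum_{i=1}^nc_i^*\Lambda(x)c_i\qquad\text{with }c_i\in\Omega .$$

Choose a unital copy of $\mathcal Z$ in $(1\otimes\mathcal Z)_\omega$ that commutes with $k$ and the $c_i$. In it choose $t_1,\dots,t_n$ and a positive element $z$ of norm one with $t_i^*t_l=\delta_{il}z$. Nonzero elements of $1\otimes\mathcal Z$ are full in $G$. As $G$ is exact, monotracial and $\mathcal Z$-stable, a full positive element Cuntz dominates every positive element of smaller rank [R2]. We have $\tau_\omega(e)=0<\tau_\omega((z-\frac12)_+)$. Coordinatewise comparison with $(z-\frac12)_+$ therefore gives $r\in G_\omega$ with $\|r\|\le2$ and $r^*zr=e$.

Let $b_0$ belong to an approximate unit of $B$. Take the finite set above to contain $b_0^2\otimes1$ and finitely many given elements $b_0bb_0\otimes p$. Then
$$s=\psi(b_0)k\sum_ic_it_ir$$
satisfies $Ls=0$, $\|s\|\le3$, and $s^*\psi(b)\sigma_1(p)s\approx\tau_P(p)\psi(b_0bb_0)e$. Kirchberg's $\varepsilon$-test [KR] now gives an exact solution of (4).

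*Step 3: stable uniqueness.* The class $[\sigma_1,\sigma_2]\in KK(P,L)$ is zero, since it vanishes on $\mathbb C1$ and $\mathbb C\to P$ is a $KK$-equivalence. Let $(\pi,H,\xi)$ be the GNS representation of $\tau_P$, and put $H^+=\mathbb C\oplus H$. In $E\otimes\mathcal B(H^+)$ define
$$\Sigma_i(p)=\sigma_i(p)\oplus(1\otimes\pi(p)),\qquad\widehat E=\Sigma_1(P)+L\otimes\mathcal K(H^+).$$
The algebra $\widehat E$ is a split extension of $P$. By (F5) there are unitaries $u_n\in\widehat E$ with $\operatorname{Ad}u_n\circ\Sigma_1\to\Sigma_2$.

*Step 4: absorption of $\pi$.* Let $Y$ be the closed span of $\psi(B)L\Omega$, a Hilbert $\Omega$-module. Define $R\colon Y\oplus(Y\otimes H)\to\Omega$ to be the inclusion on $Y$, and put
$$R\big(\psi(b)xc\otimes\pi(p)\xi\big)=\psi(b)\sigma_1(p)\,s\,xc\qquad(x\in L,\ c\in\Omega).$$
By (4) and $ex=x$, this formula preserves inner products. The two ranges are orthogonal because $Ls=0$. So $R$ is a well-defined isometric module map. It intertwines $b\otimes\Sigma_1(p)$ with left multiplication by $\psi(b)\sigma_1(p)$.

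The algebra $B\otimes L\otimes\mathcal K(H^+)$ acts on $Y\otimes H^+$ by compact operators. The rule $\theta_{\eta,\zeta}\mapsto(R\eta)(R\zeta)^*$ maps these homomorphically into $\Omega$. By the intertwining property, this extends to a \*-homomorphism
$$\lambda\colon B\otimes\widehat E\to\Omega,\qquad\lambda(b\otimes\Sigma_1(p))=\psi(b)\sigma_1(p).$$
On the first corner $B\otimes L$ it is $b\otimes x\mapsto\psi(b)x$. Hence $\lambda(b\otimes\Sigma_2(p))=\psi(b)\sigma_2(p)$.

If $(b_n)$ is an approximate unit of $B$, the contractions $\lambda(b_n\otimes u_n)$ implement an approximate Murray–von Neumann equivalence between these two maps. Removing $v$ and passing to coordinates gives such an equivalence between $\Psi\otimes1$ and $\psi\otimes j$. Since $C\otimes\mathcal Z$ is stable, they are approximately unitarily equivalent [G1, §3]. ∎

**Proposition 3.2.** *Let $A,B$ be stable and $\mathcal Z$-stable. Let $\Phi\colon A\otimes P\to B\otimes P$ be an isomorphism with $\Phi(A\otimes\mathcal W)=B\otimes\mathcal W$. Then there is an isomorphism $\chi\colon A\to B$ such that*
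$$\chi\otimes1_{\mathcal Z}\approx_u\varphi:=(\mathrm{id}_B\otimes j)\circ\Phi\circ(\mathrm{id}_A\otimes1_P).$$

*Proof.* Put $\Psi=(\mathrm{id}_A\otimes j)\circ\Phi^{-1}$ and $\psi=\Psi(\cdot\otimes1)$. If $\Phi^{-1}(J\otimes\mathcal W)=I\otimes\mathcal W$, then $\Phi^{-1}(J\otimes P)=I\otimes P$ by (3). So $\Psi(J\otimes\mathcal W)$ generates $I\otimes\mathcal Z$, which contains $\psi(J)$. Lemma 3.1 gives
$$(\psi\otimes\mathrm{id}_{\mathcal Z})\circ\varphi=(\psi\otimes j)\circ\Phi(\cdot\otimes1)\approx_u(\Psi\otimes1)\circ\Phi(\cdot\otimes1)=\mathrm{id}_A\otimes1\otimes1 .$$
By $\mathcal Z$-stability there are $\varphi'\colon A\to B$ and $\psi'\colon B\to A$ with $\varphi\approx_u\varphi'\otimes1$ and $\psi\approx_u\psi'\otimes1$. The display gives $\psi'\varphi'\approx_u\mathrm{id}_A$, and by symmetry $\varphi'\psi'\approx_u\mathrm{id}_B$. Elliott's intertwining argument gives an isomorphism $\chi\approx_u\varphi'$. ∎

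## 4. The target of the character depends only on traces

In this section $A,B$ are stable and $D=B\otimes\mathcal W$. Let $M_B(U)$ be the closed ideal of $\mathcal M(D)$ generated by $B(U)\otimes1$. Then
$$N_B(U)=M_B(U)/(B(U)\otimes\mathcal W).$$

### Comparison in the multiplier algebra

Let $g\in\operatorname{Cu}(D)$ and $x,y\in\mathcal M(D)_+$.

* Call $x$ *$g$-thin* if, for every sequence $\delta_n>0$, it is a strict sum $\sum_{n\ge0}x_n$ with $x_n\in D_+$, $[x_0]\le g$, and $[x_n]\le\delta_ng$ for $n\ge1$.
* Call $y$ *$g$-thick* if there are $\delta_n>0$ and pairwise orthogonal $y_n\in D_+$, $n\ge1$, such that $yy_n=y_n$, $[y_n]\ge\delta_ng$, and the elements $d\in D$ with $dy_n=0$ for all large $n$ are dense.

**Lemma 4.1.** *Let $x$ be $g$-thin, $y$ be $g$-thick, and $\varepsilon>0$. There are $x_0\in D_+$ with $[x_0]\le g$, and $v\in\mathcal M(D)$ with $yv=v$, such that $\|x-x_0-v^*v\|\le\varepsilon$. In particular, $x$ lies in the closed ideal generated by $y$.*

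*Proof.* Decompose $x$ using the $\delta_n$ supplied by $y$. For $n\ge1$ we have $x_n\precsim y_n$, so $(x_n-2^{-n}\varepsilon)_+=v_n^*v_n$ with $v_n\in\overline{y_nD}$. As $v_m^*v_n=0$ for $m\ne n$, every finite sum satisfies $(\sum v_n)^*(\sum v_n)\le\sum x_n$. Hence the partial sums are bounded and $\sum v_nd$ converges for $d\in D$. The density condition shows that $\sum dv_n$ converges too. Take $v=\sum v_n$. Finally, $x_0$ lies in the ideal generated by $y_1$. ∎

Fix a strictly positive $h\in\mathcal W$. Let $(e_n)$ be an approximate unit of $\mathcal W$ with $e_{n+1}e_n=e_n$. The element $w_n=e_{n+1}-e_n$ has rank at most $1-\tau_{\mathcal W}(e_{n-1})$, which decays as fast as we like after passing to a subsequence. Using the elements $a\otimes w_n$ and $a\otimes w_{2n}$, and (F4), we see that for $a,a'\in B_+$ with $a'a=a$,
$$a\otimes1\text{ is }[a\otimes h]\text{-thin},\qquad a'\otimes1\text{ is }[a\otimes h]\text{-thick}.\tag{5}$$

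**Lemma 4.2.** *An isomorphism $\alpha\colon A\otimes\mathcal W\to B\otimes\mathcal W$ over $X$ maps $M_A(U)$ onto $M_B(U)$, and hence $N_A(U)$ onto $N_B(U)$.*

*Proof.* Let $a\in A(U)_+$ and $a_\varepsilon=(a-\varepsilon)_+$. For small $\eta>0$,
$$[a_\varepsilon\otimes h]\le2[a_\varepsilon\otimes(h-\eta)_+]\ll2[a\otimes h].$$
Let $b$ be strictly positive in $B(U)$. Then $2[\alpha(a\otimes h)]\le\sup_kg_k$, where $g_k=k[(b-1/k)_+\otimes h]$. So $[\alpha(a_\varepsilon\otimes h)]\le g_k$ for some $k$. By (5), $\alpha(a_\varepsilon\otimes1)$ is $g_k$-thin, and some element of $B(U)\otimes1$ is $g_k$-thick. Lemma 4.1 gives $\alpha(M_A(U))\subseteq M_B(U)$. The reverse inclusion follows by symmetry. ∎

### Two constructions in the corona

We use a technique of Manuilov and Thomsen; compare [PW]. Let $(e_n)$ be an approximate unit of $D$ with $e_0=0$ and $e_{n+1}e_n=e_n$. Put $d_n=(e_n-e_{n-1})^{1/2}$. Then $\sum d_n^2=1$ strictly, and $d_md_n=0$ for $|m-n|\ge2$.

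Let $(d'_n)$ be a second such sequence, and let $l\in\{-1,0,1\}$. If $x_n\in\overline{d'_{n+l}Dd_n}$ is a bounded sequence, then $\sum x_n$ converges strictly and
$$\Big\|\sum x_n+D\Big\|\le2\limsup\|x_n\|.\tag{6}$$
Indeed, the even terms are mutually orthogonal, and so are the odd terms. We write $\equiv$ for equality modulo $D$.

**Lemma 4.3.** *Let $C$ be separable, and let $\lambda,\mu\colon C\to\mathcal Q(D)$ be related by a path of contractions as in (F2)(b). Then a unitary of $M_2(\mathcal M(D))$ conjugates $\mu\oplus0$ to $\lambda\oplus0$.*

*Proof.* Lift the path to a continuous path of contractions. Sample it at times tending to infinity, to get $z_n\in\mathcal M(D)$ with $\|z_{n+1}-z_n\|\to0$. For a dense sequence $(c_i)$ in $C$, choose lifts $x_i$ of $\lambda(c_i)$ and $y_i$ of $\mu(c_i)$. Let $r_{n,i}$ denote either $z_n^*x_iz_n-y_i$ or $z_ny_iz_n^*-x_i$.

Choose $(e_n)$ so that, for $n\ge2$ and $i\le n+1$, the element $d_n$ commutes within $2^{-n}$ with $x_i,y_i,z_i$, and $\|d_nr_{n,i}\|\le\|r_{n,i}+D\|+2^{-n}$. The contraction $z=\sum d_nz_nd_n$ then satisfies, by (6),
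$$z^*x_iz-y_i\equiv\sum_nd_n(z_n^*x_iz_n-y_i)d_n\equiv0,$$
and likewise $zy_iz^*\equiv x_i$.

Thus the image $v$ of $z$ satisfies $v^*\lambda(\cdot)v=\mu$ and $v\mu(\cdot)v^*=\lambda$. Multiplicativity of $\mu$ gives $(1-vv^*)\lambda(c)v=0$. Hence $\lambda(c)v=v\mu(c)$ and $v^*v\mu(c)=\mu(c)$. The required unitary is
$$\begin{pmatrix}z&-(1-zz^*)^{1/2}\\(1-z^*z)^{1/2}&z^*\end{pmatrix}.\qquad∎$$

Let $F(D)=(D_\omega\cap D')/\operatorname{Ann}(D)$ be Kirchberg's central sequence algebra [Ki]. Let $\Theta$ be the Bunce–Deddens algebra of type $2^\infty$, the crossed product of the dyadic odometer. It is simple and monotracial, and it embeds unitally in $M_{2^\infty}$, for instance by (F3).

**Lemma 4.4.** *Every unitary $v\in F(D)$ is joined to $1$ by a unitary path of length at most $8$.*

*Proof.* Since $D$ is $M_{2^\infty}$-stable, $F(D)$ contains a unital copy of $M_{2^\infty}\supseteq\Theta$ that commutes with $v$. This gives a \*-homomorphism
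$$\lambda\colon C=C(\mathbb T)\otimes\Theta\otimes D\to D_\omega,\qquad f\otimes t\otimes x\mapsto f(v)tx .$$
Let $u\in\Theta$ be the canonical unitary, and let $\zeta\in C(\mathbb T)$ be the coordinate function. Applying the dual action fibrewise defines an automorphism $\beta$ of $C$. It fixes $1\otimes1\otimes D$ and satisfies $\beta(1\otimes u\otimes x)=\zeta\otimes u\otimes x$.

Every trace on $C$ is the product of a trace on $C(\mathbb T)\otimes D$ with the trace of $\Theta$, so it is fixed by $\beta$. By (F1)(b), $\beta\approx_u\mathrm{id}$. Multiply the implementing unitaries by an approximate unit of $C$, apply $\lambda$, and use the $\varepsilon$-test. This gives a unitary $y\in F(D)$ with $yuy^*=vu$. Hence $v=(yuy^*)u^*$. Finally, $u$ is joined to $1$ in $M_{2^\infty}$ by a path of length at most $4$. ∎

**Proposition 4.5.** *Let $\alpha\in\operatorname{Aut}(D)$ fix all traces. On any separable subalgebra of $\mathcal Q(D)$, it agrees with an inner automorphism of $\mathcal Q(D)$.*

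*Proof.* Arguing by contradiction, Lemma 4.4 yields the following statement. Let $k\ge1$, and let $\mathcal F\subseteq D$ be a finite set of contractions. For every sufficiently central unitary $v\in\mathcal M(D)$ there are contractions $v_0=1,v_1,\dots,v_k=v$ in $\mathcal M(D)$ such that, for $x\in\mathcal F$,
$$\|[v_i,x]\|,\quad\|(v_i^*v_i-1)x\|,\quad\|(v_iv_i^*-1)x\|,\quad\|(v_{i+1}-v_i)x\|\quad\text{are all}<9/k.$$

Let $(s_i)$ be a sequence of contractions in $\mathcal M(D)$. Choose $(d_n)$ with $\|[d_n,s_i]\|<2^{-n}$ for $i\le n$. Put
$$\mathcal F_n=\{d_l,\ s_id_l,\ d_ld_m: i,l,m\le n+2\}.$$
Divide $\mathbb N$ into consecutive blocks, the $k$th of length $k$, and let $n_k$ be the last index of the $k$th block.

By (F1)(b), choose unitaries $u_k\in\mathcal M(D)$ such that $\operatorname{Ad}u_k$ is within $1/k$ of $\alpha$ on $\mathcal F_{n_k}$, and such that $v=u_k^*u_{k+1}$ is sufficiently central for $(k,\mathcal F_{n_k})$. Along the $k$th block, let $w_n$ run through $u_kv_0,\dots,u_kv_{k-1}$. Then, uniformly for $x\in\mathcal F_n$,
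$$w_nx-\alpha(x)w_n,\quad(w_n^*w_n-1)x,\quad(w_nw_n^*-1)\alpha(x),\quad(w_{n+1}-w_n)x\ \longrightarrow\ 0.$$

Put $w=\sum\alpha(d_n)w_nd_n$. By (6),
$$w^*w=\sum_{|m-n|\le1}d_mw_m^*\alpha(d_md_n)w_nd_n\equiv\sum_{|m-n|\le1}d_m^2d_n^2=1,$$
and similarly $ww^*\equiv1$. Moreover,
$$ws_i-\alpha(s_i)w\equiv\sum_n\alpha(d_n)\big(w_ns_i-\alpha(s_i)w_n\big)d_n\equiv0,$$
because $w_ns_id_n\approx\alpha(s_id_n)w_n\approx\alpha(s_i)w_nd_n$. ∎

## 5. Proof of Theorem A

For (1) and (2) we may assume that $A$ and $B$ are stable. Put $D=B\otimes\mathcal W$.

**Part (1).** By (F1)(a), choose $\alpha\colon A\otimes\mathcal W\to D$ inducing $\gamma$. By Lemma 4.2 it induces an isomorphism $\bar\alpha\colon N_A\to N_B$ that respects the ideals indexed by $U$. Put $\gamma_*=\bar\alpha_*$.

Two choices of $\alpha$ differ by an automorphism that fixes all traces. By Proposition 4.5, on a given separable $S\subseteq N_B$ this automorphism equals $\operatorname{Ad}w$ for a unitary $w\in\mathcal Q(D)$. Choose a separable $S'$ with $S\subseteq S'\subseteq N_B$ on which $w$ acts as a multiplier. Then $\operatorname{Ad}w$ acts trivially on $KK(X;C,S')$. So $\gamma_*$ is independent of $\alpha$, and functoriality follows.

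**Part (2).** An isomorphism $\chi$ gives (1), with $\alpha=\chi\otimes\mathrm{id}$ and $\kappa=[\chi]$.

Conversely, assume (1) and choose $\alpha$ as above. The first-factor embeddings $i_A\colon A\to A\otimes\mathcal O_\infty$ and $i_B$ are $KK(X)$-equivalences. By (F2)(a) there is an isomorphism $\theta\colon A\otimes\mathcal O_\infty\to B\otimes\mathcal O_\infty$ over $X$ with $[\theta i_A]=[i_B]\circ\kappa$.

Let $\beta_B\colon B\otimes\mathcal O_\infty\to N_B$ be the Busby map of $B\otimes P\subseteq\mathcal M(D)$, so that $\beta_Bi_B=\iota_B$. Define $\beta_A$ in the same way, and put
$$\lambda=\bar\alpha\beta_A,\qquad\mu=\beta_B\theta .$$
Equation (1) says that $[\lambda i_A]=[\mu i_A]$. Hence $[\lambda]=[\mu]$ in $KK(X;A\otimes\mathcal O_\infty,S)$ for some separable $S\subseteq N_B$.

The image of $A(U)\otimes\mathcal O_\infty$ under either map generates $N_B(U)$. Fix a countable basis of $X$ that is closed under finite unions. By enlarging $S$ countably many times, we arrange that for $U$ in this basis, either image generates $S\cap N_B(U)$ as an ideal of $S$. The same then holds for all open $U$. Indeed, $U\mapsto N_B(U)$ preserves increasing suprema, and so does intersection with $S$.

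By (F2)(b) and Lemma 4.3, a unitary $u\in M_2(\mathcal M(D))$ conjugates $\lambda\oplus0$ to $\mu\oplus0$. Put
$$E_1=\alpha(A\otimes P),\qquad E_2=B\otimes P,\qquad\widehat E_i=(E_i\oplus0)+M_2(D).$$
Then $u\widehat E_1u^*=\widehat E_2$.

The projection $1\oplus0$ is a full multiplier of $\widehat E_i$. Since $A$ and $B$ are stable, it has the form $p\otimes1$ for a decomposition $\widehat E_i\cong E_i'\otimes\mathcal K$. By [Br, Lemma 2.5] there is an isometry $w_i\in\mathcal M(\widehat E_i)$ with range projection $1\oplus0$. Therefore
$$\Phi=\operatorname{Ad}(w_2uw_1^*)\circ\alpha\colon A\otimes P\to B\otimes P$$
is an isomorphism. Up to multiplier unitaries, it restricts to $\alpha$ on the ideals and induces $\theta$ on the quotients. Proposition 3.2 gives an isomorphism $\chi\colon A\to B$.

The unital maps $\mathbb C\to P\to\mathcal O_\infty$ and $j$ are $KK$-equivalences. Hence $\chi$ induces $\kappa_*$ on the $K$-theory of each subquotient. For $\tau\in T(B)$, the trace $\tau\otimes\tau_P$ is the smallest extension of $\tau\otimes\tau_{\mathcal W}$ to $B\otimes P$. Thus $(\tau\otimes\tau_P)\circ\Phi=\gamma(\tau)\otimes\tau_P$, and so $\tau\circ\chi=\gamma(\tau)$.

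**Part (3).** Necessity is clear. Conversely, take $\chi$ from (2). The full projections $\chi(1_A\otimes e_{11})$ and $1_B\otimes e_{11}$ have the same $K_0$-class. They are equivalent by (F7), so their corners are isomorphic. ∎

## 6. The $K$-theory of $N_B$

Let $B$ be stable and $D=B\otimes\mathcal W$. Let $U$ be compact and open, and put $J=B(U)$ and $M=M_B(U)$. Each $\tau\in T(J)$ extends canonically from $J\otimes\mathcal W$ to $\mathcal M(D)$. For $x\in\mathcal M(D)_+$, the resulting function $\hat x$ on $T(J)$ is lower semicontinuous. For simple algebras, computations of the following kind go back to Elliott and Lin.

**Proposition 6.1.** *We have $K_1(M)=0$, and $[q]\mapsto\hat q$ is an isomorphism $K_0(M)\to\operatorname{Aff}(J)$. The algebra $N_B(U)$ has the same $K$-theory.*

*Proof.* The last assertion holds because $K_*(J\otimes\mathcal W)=0$.

*Step 1: projections.* By compactness, $J$ has a full element $a=(b-\varepsilon)_+$. Some $(a-\delta)_+$ is still full, so $\tau(a)\le c\,\tau((a-\delta)_+)$ for a constant $c$ and all $\tau$. It follows that $T_f(J)=\{\tau:\tau(a)<\infty\}$ is open in $T(J)$, with compact, possibly empty, base $\{\tau(a)=1\}$. It also follows that every strictly positive $f\in\operatorname{Aff}(J)$, extended by $\infty$, is continuous on $T(J)$.

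By (F4), $f$ is the rank function of a positive element of $J\otimes\mathcal W$. Using $\mathcal Z$-stability, tensor this element with a positive element of $\mathcal Z$ that has spectrum $[0,1]$ and rank $1$. Its hereditary subalgebra then has no nonzero unital quotient. By Kasparov's stabilization theorem we obtain a projection $p_f\in\mathcal M(D)$ such that $\hat p_f=f$, and $p_fDp_f$ is full in $J\otimes\mathcal W$ and has no nonzero unital quotient.

*The projection $p_f$ is $g$-thick for every strictly positive $g\in\operatorname{Aff}(J)$.* Let $x$ be strictly positive in $p_fDp_f$. For each $t>0$, the elements $\phi(x)$ with $\phi\in C_c(0,t)_+$ generate $p_fDp_f$ as an ideal, since the quotient would be unital. By compactness one of them is full. So there are full elements $y_n=\phi_n(x)$, where the $\phi_n$ have disjoint supports tending to $0$. The rank of $y_n$ is bounded away from zero on the base and is infinite off $T_f(J)$. Hence $[y_n]\ge\delta_ng$ for some $\delta_n>0$.

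Call a projection $q\in\mathcal M(D)$ *continuous* if $qD\subseteq J\otimes\mathcal W$ and $\hat q$ is finite and continuous on $T_f(J)$.

*A continuous $q$ is $g$-thin for every strictly positive $g\ge\hat q$.* Given $(\delta_n)$, Dini's theorem provides an approximate unit $(e_n)_{n\ge0}$ of $qDq$ with $e_{n+1}e_n=e_n$ and $\hat q-\hat e_{n-1}\le\delta_ng$ on $T_f(J)$. Take $x_0=e_1$ and $x_n=e_{n+1}-e_n$.

Now $[a\otimes h]$ dominates a positive multiple of each such $g$. Also $[(b'-\eta)_+\otimes h]$ is dominated by a multiple of $g$, for $b'\in J_+$ and $\eta>0$. Lemma 4.1 and (5) show that $M$ contains all continuous projections and is generated by each $p_f$.

If $0\le x\le p_f$, then $\hat x$ and $\widehat{p_f-x}$ are lower semicontinuous with continuous sum. So $\hat x$ is continuous on $T_f(J)$. Consequently $x\mapsto\hat x$ maps $\operatorname{Ped}(M)_{sa}$ into $\operatorname{Aff}(J)$. The induced map $K_0(M)\to\operatorname{Aff}(J)$ is onto, because its range contains every strictly positive $f$.

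Fix one such $f$. Since $D$ is stable, we can form countable direct sums in $\mathcal M(D)$. By uniform convergence on the base,
$$\text{if }q_n\in M\text{ are projections with }\hat q_n=O(2^{-n})f,\text{ then }\textstyle\bigoplus_nq_n\in M.\tag{7}$$

*Step 2: $K_1(M)=0$.* As $M$ has a full projection, any class is represented by a unitary $u_0\in q_0Mq_0=\mathcal M(q_0Dq_0)$ for some projection $q_0\in M$.

Suppose $u_n\in q_nMq_n$ is given. By (F7) it lies within distance $1$ of a unitary that commutes with a unital copy of $M_2$ in $q_nMq_n$. That unitary has the form $\operatorname{diag}(v,v)$, and a rotation joins it to $\operatorname{diag}(v^2,1)$. Put $q_{n+1}=e_{11}$ and $u_{n+1}=v^2$.

Then $\hat q_n=2^{-n}\hat q_0$, and $u_n$ is joined to $u_{n+1}+(q_n-q_{n+1})$ by a path whose Lipschitz constant is independent of $n$. By (7),
$$\Big[\bigoplus_{n\ge0}u_n\Big]=\Big[\bigoplus_{n\ge1}u_n\Big]\quad\text{in }K_1(M).$$
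Hence $[u_0]=0$.

*Step 3: injectivity on $K_0$.* Let $\xi=[q']-[q]$ with $\hat q=\hat q'$ on $T_f(J)$. After adding $p_f$ to both projections, $g=\hat q=\hat q'$ is strictly positive, and the equality holds on all of $T(J)$. Put $p_n=p_{2^{-n}f}$.

Apply Lemma 4.1 to $q$ and $p_n$. The element $x_0$ has class at most $g$, so it is approximately $w^*w$ with $q'w=w$. Hence $q\precsim q'\oplus p_n$. So there is a projection $r_n$ with $q\oplus r_n\sim q'\oplus p_n$. We have $[r_n]-[p_n]=\xi$, and $\hat r_n=2^{-n}f$ on $T_f(J)$.

The projections $r_n\oplus p_{n+1}$ and $r_{n+1}\oplus p_n$ are full and have the same $K_0$-class. They are equivalent by (F7). Summing these equivalences gives
$$\bigoplus_{n\ge0}r_n\oplus\bigoplus_{n\ge1}p_n\ \sim\ \bigoplus_{n\ge1}r_n\oplus\bigoplus_{n\ge0}p_n .$$
All four sums lie in $M$ by (7). Thus $\xi=[r_0]-[p_0]=0$. ∎

**Corollary 6.2.** *Let $U'\subseteq U$ be compact and open, and put $I=B(U')$ and $J=B(U)$. Then*
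$$K_0\big(N_B(U)/N_B(U')\big)=\operatorname{Aff}(J)/\operatorname{Aff}(I),$$
*and $\iota_B$ induces $\rho_{J,I}$. The isomorphism $\bar\alpha$ of Section 5 acts on these groups by composition with $\gamma$.*

*Proof.* We may replace $N_B$ by $M_B$. The formula follows from the six-term sequence. Definition (2) also makes sense for the pair $M_B(U')\subseteq M_B(U)$, with values in $\operatorname{Aff}(J)/\operatorname{Aff}(I)$. On classes coming from $K_0(M_B(U))$ it is $[q]\mapsto\hat q$, and all classes arise this way. So (2) is exactly the stated identification.

The map $b\mapsto b\otimes1$ preserves traces, and it takes full elements of Pedersen ideals to such elements. It therefore commutes with (2). The last assertion holds because $\alpha$ induces $\gamma$. ∎

## 7. Finitely many ideals

Let $X$ be finite. Let $U_x$ be the smallest open set containing $x$, and write $\operatorname{Aff}(U)=\operatorname{Aff}(B(U))$.

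**Lemma 7.1.** *Suppose we are given finitely many pairs of open sets $U_i'\subseteq U_i$, real vector spaces $G_i$, and linear maps $\ell_i\colon\operatorname{Aff}(U_i)/\operatorname{Aff}(U'_i)\to G_i$. Assume that for every $x$ the induced map*
$$\operatorname{Aff}(U_x)\to\bigoplus_{i:\ x\in U_i\setminus U_i'}G_i$$
*is bijective. If $\operatorname{Prim}A=X$ and the simple subquotients of $A$ satisfy the UCT, then the induced map*
$$KK(X;A,N_B)\to\bigoplus_i\operatorname{Hom}\big(K_0(A(U_i)/A(U_i')),G_i\big)$$
*is bijective.*

*Proof.* The assignment $U\mapsto N_B(U)$ need not preserve intersections, so we first reduce to the setting of [MN1]. Let $Y$ be the product of copies of the Sierpiński space indexed by the open subsets of $X$. It contains $X$ as a subspace. A family of ideals $S(U)$ is the same as a structure of C\*-algebra over $Y$. Equivariance of Kasparov modules passes to finite sums and intersections of ideals, so $KK(X;C,S)=KK(Y;C,S)$.

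The system of separable $S\subseteq N_B$ is countably directed. Hence $KK(X;\,\cdot\,,N_B)$ is a cohomological functor that takes countable sums to products. So is the right-hand side, since each $G_i$ is injective as an abelian group.

Let $i_x\mathbb C$ be the algebra $\mathbb C$ placed at $x$. By [MN1], $KK_*(X;i_x\mathbb C,N_B)=K_*(N_B(U_x))$. By Proposition 6.1 and the hypothesis, our natural transformation is bijective on $i_x\mathbb C$ and on its suspension. It is therefore bijective on the localizing subcategory these objects generate. That subcategory contains $A$, by [MN1, §4]. ∎

By Corollary 6.2, the two sides of (1) induce the maps $\rho^B\circ\kappa_*$ and $\gamma^*\circ\rho^A$ on $K_0(A(U)/A(U'))$. So under the hypotheses of the lemma, (1) holds exactly when these maps agree after composition with each $\ell_i$.

**Proof of Theorem B.** Necessity is clear. For sufficiency, let $\emptyset=U_0\subset U_1\subset\dots\subset U_n=X$ be the open sets. For such $X$, an isomorphism of filtered $K$-theory lifts to an invertible $\kappa\in KK(X;A,B)$ by [MN2]; the case $n=2$ is due to Bonkat.

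The diagram of vector spaces $\operatorname{Aff}(U_1)\to\dots\to\operatorname{Aff}(U_n)$ is a direct sum of interval diagrams. That is, there are spaces $G_{ab}$, $1\le a\le b\le n$, with
$$\operatorname{Aff}(U_m)=\bigoplus_{a\le m\le b}G_{ab},$$
and each arrow is the identity on the common summands and zero on the others. The projections $\operatorname{Aff}(U_b)/\operatorname{Aff}(U_{a-1})\to G_{ab}$ satisfy the hypothesis of Lemma 7.1. Hence (1) holds, and Theorem A applies. ∎

**Proof of Theorem D.** For each simple subquotient $B(y)$, choose one trace on each extremal ray of $T_f(B(y))$. Extend it canonically along $B\to\mathcal M(B(y))$. Call the resulting traces $\tau_i$. Let $B(U_i')$ be the kernel of $\tau_i$, and let $B(U_i)$ be the largest ideal on which $\tau_i$ is densely finite.

A densely finite trace is uniquely the sum of the canonical extension of its restriction to a given minimal ideal and a densely finite trace on the quotient. By induction, $T_f(B(U_x))$ is the simplicial cone spanned by those $\tau_i$ that are densely finite and nonzero on $B(U_x)$. These are the $\tau_i$ with $x\in U_i\setminus U'_i$.

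So Lemma 7.1 applies, with $G_i=\mathbb R$ and $\ell_i$ the evaluation at $\tau_i$. The map $\ell_i\circ\rho$ is the ordinary pairing of $\tau_i$ with $K_0(B(U_i)/B(U'_i))$. Hence compatibility with the ordinary pairings implies (1). The converse follows from Corollary 6.2. ∎

**Proof of Corollary C.** The extension algebras $A,B$ are $\mathcal Z$-stable [TW]. Assume that they are stable, with ideals $I_A,I_B$, and let $\eta$ be an isomorphism of the ordered six-term sequences.

Sorting traces by the largest ideal on which they are densely finite gives
$$T(A)=T_f(A)\sqcup T_f(I_A)\sqcup\{\infty\}.$$
By real rank zero and exactness, the first two pieces are the cones of positive homomorphisms from $K_0(A)$ and $K_0(I_A)$ to $\mathbb R$ (by [BH] and Haagerup's theorem on quasitraces). So $\eta$ defines a bijection $\gamma\colon T(B)\to T(A)$ compatible with these two pairings.

Let $p\in A$ be a nonzero projection.

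* If $p\in I_A$, then $\eta[p]\in K_0(I_B)$ is the class of a nonzero projection $p'$. This holds also when $[p]=0$, since both ideals are then purely infinite. We get $\gamma(\tau)(p)=\tau(p')$ for all $\tau$.
* If $p\notin I_A$, then $p$ is full and $[p]$ is an order unit. So $n\eta[p]$ is the class of a full projection $p'$ for some $n$. We get $n\gamma(\tau)(p)=\tau(p')$ for all $\tau$.

Evaluations at projections are continuous and linear, and they separate the points of these compact cones. Hence $\gamma$ is a cone isomorphism.

Finally, $K_0(A)\to K_0(A/I_A)$ is onto, because projections lift. So the third pairing in Theorem B is determined by the second, and Theorem B applies. ∎

## 8. Proof of Theorem E

Gong, Jiang and Li [GJL] used determinants to distinguish AH algebras with the ideal property. Here a determinant obstruction appears with a single ideal.

**The ideal.** The algebra $\Theta'=\Theta\otimes M_{2^\infty}$ has $K_0=K_1=\mathbb Z[\frac12]$. Take a unitary $u_0\in\Theta'$ with nonzero class. Starting from $q_0=1$, construct $q_n,u_n\in\Theta'$ as in Step 2 of Proposition 6.1. Let $J$ be the corner of $\Theta'\otimes\mathcal K$ cut out by $\bigoplus q_n$. The same argument shows that $[u_0]$ vanishes in $K_1(\mathcal M(J))$.

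The trace of $J$ is bounded, so $\mathcal Q(J)$ is purely infinite and simple [L]. Hence $[u_0]$ is the image of a projection of $\mathcal Q(J)$ under the exponential map. Lift this projection to a positive contraction $h_0\in\mathcal M(J)$. By functional calculus we may assume that $h_0-h_0^2\in\operatorname{Ped}(J)$.

By [JS], there is a unital simple separable nuclear $\mathcal Z$-stable UCT algebra $C$ with $(K_0,[1],K_1)=(\mathbb Z,1,0)$ whose extremal tracial states form the space $\mathbb N\cup\{\infty\}$. Put $I=J\otimes C\otimes\mathcal K$ and $e=q_0\otimes1\otimes e_{11}$. Normalize the extremal traces $\tau_n$ of $I$ by $\tau_n(e)=1$.

Then $\operatorname{Aff}(I)$ is the space of convergent sequences, and $K_0(I)$ pairs as the constant sequences with values in $\mathbb Z[\frac12]$. Regard $h_0$ as $h_0\otimes1\otimes e_{11}\in\mathcal M(I)$. It has constant trace $c$.

**The extensions.** For $n\ge1$ put
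$$f(n)=n,\qquad g(n)=\begin{cases}n,&n\text{ odd},\\ n+\frac13,&n\text{ even},\end{cases}$$
and put $f(\infty)=g(\infty)=\infty$. These functions are strictly positive and lower semicontinuous. By [ERS] and Kasparov's stabilization theorem, they are the traces of projections $p_f,p_g\in\mathcal M(I)$. Define
$$h_f=h_0\oplus p_f,\qquad E_f=I+\mathbb Ch_f\subseteq\mathcal M(I),$$
and define $h_g,E_g$ likewise. Our algebras are $E_f\otimes\mathcal Z$ and $E_g\otimes\mathcal Z$. Each has exactly one nontrivial ideal, with quotient $\mathcal Z$. Tensoring with $\mathcal Z$ changes none of the invariants, so we compute with $E_f$ and $E_g$.

**$K$-theory agrees.** In both cases the exponential map $\mathbb Z\to K_1(I)$ sends $1$ to $[u_0]$, so it is injective. Both middle algebras have $K_0=K_0(I)$ and $K_1=K_1(I)/\mathbb Z[u_0]$. The identification of the six-term sequences lifts to a $KK(X)$-equivalence [MN2].

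**Traces agree.** Write $h=h_f$, and choose $m$ with $[h-h^2]\le m[e]$. The element $h-(1-\varepsilon)^{-1}(h-\varepsilon)_+$ is positive, has norm at most $\varepsilon$, and lies in the hereditary subalgebra generated by $h-h^2$. Hence $h\in\operatorname{Ped}(E_f)$, and
$$\tau(h)\le(1-\varepsilon)^{-1}\tau((h-\varepsilon)_+)+\varepsilon m\,\tau(e)\qquad(\tau\in T(E_f)).$$
It follows that $\tau\mapsto\tau(h+e)$ is continuous. It is finite exactly on the densely finite traces.

Identify $T(I)$ with the finite measures on $\mathbb N\cup\{\infty\}$ together with the infinite trace. Then $\tau\mapsto(\tau|_I,\tau(h+e))$ is a cone isomorphism
$$T(E_f)\cong\{(\mu,s)\in T(I)\times[0,\infty]: s\ge\mu(1+c+f)\}.$$
The same holds for $g$. The map
$$(\mu,s)\mapsto(\mu,\ s+\mu(g-f)),$$
which fixes the points with $s=\infty$, is a linear bijection between the two cones. It is continuous where $s=\infty$, because $g\ge f$. It is continuous where $s<\infty$, because $g-f$ is bounded and measures with $\mu(f)$ bounded are uniformly tight on $\mathbb N$. By compactness it is a homeomorphism.

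This map preserves restrictions to $I$ and fixes the traces $(0,s)$ of the quotient. So it respects all three ordinary pairings.

**The algebras differ.** The path $t\mapsto\exp(2\pi ith_f)$ shows that $\rho_{E_f,I}$ sends the positive generator of $K_0(E_f/I)$ to the class of $\hat h_f$. On the canonical extension of $\tau_n$, this function has the value $c+f(n)$. The same holds for $g$.

A stable isomorphism would preserve the ideal and this generator. It would act on $K_0(I)$ as multiplication by some $2^k$, and it would permute the isolated extremal rays of $T_f(I)$. By naturality of $\rho$, there would be a permutation $\sigma$ of $\mathbb N$ such that the sequence
$$2^k\big(c+\sigma(n)\big)-\big(c+g(n)\big)$$
belongs to $\operatorname{Aff}(I)$, that is, converges.

But $2^k\sigma(n)-g(n)$ lies in $2^{-|k|}\mathbb Z$ for odd $n$, and in $2^{-|k|}\mathbb Z-\frac13$ for even $n$. These sets are closed and disjoint, so the sequence does not converge. ∎
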